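\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Th}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Le}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\bd}{\partial_\infty}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\ol}{\overline}

\begin{document}

\title[The Duality Condition in Finite Volume]{The Duality Condition for Singular Manifolds of Nonpositive Curvature and Finite Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 \emph{Mathematics Subject Classification.} Primary 53C23, 37D40; Secondary 20F67.}
\thanks{\emph{Key words and phrases.} Duality condition, closing lemma, Hadamard space, Liouville measure, finite volume.}

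\begin{abstract}
We prove that every geodesic in a complete locally $CAT(0)$ topological manifold of finite volume is nonwandering. The metric may have arbitrary singularities. The Closing Lemma conjectured by Ballmann and Buyalo follows for these manifolds. Both results extend to geodesically complete spaces of pure dimension, provided one explicit type of link does not occur.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the recurrence of geodesics in singular spaces of nonpositive curvature and finite volume. By a \emph{Hadamard space} we mean a proper, geodesically complete $CAT(0)$ space. A line in such a space has \emph{rank one} if it bounds no flat half plane, and an isometry has rank one if it translates such a line. W.~Ballmann and S.~Buyalo (\cite{BBu}) conjectured a positive answer to the following question for groups with full limit set.

\vspace{3mm}
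\noindent
\emph{Closing Lemma.} Let $\Gamma$ be a group of isometries of a Hadamard space that contains a rank one line. Does $\Gamma$ contain a rank one isometry?
\vspace{3mm}

The answer is yes if $\Gamma$ satisfies the \emph{duality condition} of S.~Chen and P.~Eberlein (\cite{CE}), which says that every line is nonwandering modulo $\Gamma$ (see Section \ref{groups}). For a Riemannian manifold of finite volume this condition follows at once from the Poincar\'e recurrence theorem. For singular spaces it was posed as a problem by Ballmann, already in the cocompact case (\cite[Question III.1.6]{Ba}).

For proper and cocompact actions the Closing Lemma was proved for piecewise smooth $2$-complexes (\cite{BBr}), for cube complexes (\cite{CS}) and for spaces without $3$-flats (\cite{S1}). Very recently N.~Cavallucci, A.~Lytchak and S.~Stadler (\cite{CLS1}, see also \cite{CLS2}) proved it, together with rank rigidity, for all such actions on Hadamard spaces. Their method uses the group to pull back an arbitrary ray to a compact set, and so depends on cocompactness. As far as we know, the finite volume case, which is the setting of the classical Riemannian theory, has remained open even for manifolds with a singular metric. We settle it for these.

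\vspace{3mm}
\noindent
{\bf Theorem \ref{manifold}.}
\emph{Let $V=X/\Gamma$ be a complete locally $CAT(0)$ length space which is a topological manifold, or only a homology manifold, of dimension $n\ge2$. If $\cH^n(V)<\infty$, then $\Gamma$ satisfies the duality condition.}
\vspace{3mm}

Here $\cH^n$ is the Hausdorff measure. We assume neither a polyhedral structure nor bounded geometry, and $\Gamma$ need not be finitely generated. Theorem \ref{manifold} is a case of the next result, which allows branching. A link is \emph{lopsided} if it has diameter larger than $\pi$ and contains a very special closed subset; see Definition \ref{lop}.

\vspace{3mm}
\noindent
{\bf Theorem \ref{main}.}
\emph{Let $X$ be a purely $n$-dimensional Hadamard space, $n\ge2$, none of whose iterated links is lopsided. Then every closed unimodular group $\Gamma\subset Isom(X)$ of finite covolume satisfies the duality condition.}

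\vspace{3mm}
\noindent
{\bf Corollary \ref{closing}.}
\emph{Let $X$ and $\Gamma$ be as in Theorem \ref{main} or Theorem \ref{manifold}, and suppose $X$ contains a rank one line. Then $\Gamma$ contains a rank one isometry and a free group of rank two, the axes of elements of $\Gamma$ are dense in the space of lines, and the geodesic flow is topologically transitive modulo $\Gamma$.}
\vspace{3mm}

We do not know whether the assumption on the links can be removed. We also do not treat spaces of mixed dimension, or the classification of finite volume spaces without rank one lines.

The proof begins with an invariant Liouville measure on the space of lines. For polyhedra such a measure was constructed by Ballmann and M.~Brin (\cite{BBr}), and we use their rule of continuing a geodesic at random where the space branches; for spaces with a lower curvature bound see \cite{KLP}. The measure alone does not suffice, since its support can be small. On a flat surface with cone points, for instance, the support misses every geodesic that makes angles larger than $\pi$ on both sides of a cone point.

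To reach the other geodesics we fix a closed invariant set $M$ at infinity and consider the largest angle between a geodesic and $M$. This angle is monotone, hence constant along recurrent lines, an observation that is classical in the Riemannian case (compare \cite{EH}, \cite{Ba}). We show that it is constant along all lines. Its continuous variation vanishes because of a linear bound on the tangential branching of geodesics (Lemma \ref{branch}), which holds in every Hadamard space. Its jumps are analyzed in tangent cones. There we meet a one-sided version of the symmetric sets of Lytchak (\cite{L}), and this is how lopsided links arise. R.~Ricks (\cite{R}) met a similar exceptional case for one-dimensional Tits boundaries.

Section \ref{pre} contains background, in particular the structure theory of Lytchak and K.~Nagano on which we rely. The Liouville measure is built in Section \ref{liouville}, and the angle function is introduced in Section \ref{angles}. Section \ref{diffuse} deals with its continuous variation. In Section \ref{jumps} we exclude jumps and prove the results above.

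\section{Preliminaries}\label{pre}

General references for this section are \cite{Ba}, \cite{BH} and \cite{LN1}.

\subsection{Angles and Ideal Points}

Let $X$ be a Hadamard space. We write $\bd X$ for its ideal boundary with the cone topology, $\angle_T$ for the Tits angle, and $b_\xi$ for a Busemann function of $\xi\in\bd X$. The \emph{link} $\Sigma_x$ is the space of directions at $x$, and the tangent cone $T_xX$ is the Euclidean cone $C(\Sigma_x)$. The map $\log_x:X\to T_xX$ is $1$-Lipschitz and onto. The direction at $x$ toward $\xi\in\bd X$ depends continuously on $\xi$; for $v\in\Sigma_x$ we denote its angle with $v$ by $\angle(v,\xi)$. One always has $\angle_x\le\angle_T$.

Geodesics have unit speed. The forward and backward directions of a geodesic $c$ at time $t$ are $c^+(t)$ and $c^-(t)$. The function $b_\xi\circ c$ is convex, with right derivative $-\cos\angle(c^+(t),\xi)$ and left derivative $\cos\angle(c^-(t),\xi)$. Thus for $s<t$
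\begin{equation}\label{mono}
\pi-\angle(c^-(s),\xi)\le\angle(c^+(s),\xi)\le\pi-\angle(c^-(t),\xi).
\end{equation}
If $c$ is a ray, then $\angle(c^+(t),\xi)$ tends to $\angle_T(c(+\infty),\xi)$ as $t\to\infty$.

Suppose pointed Hadamard spaces converge in the Gromov--Hausdorff sense. Convergence of ideal points then means convergence of the rays from the base points. If $x_j\to x$, $y_j\to y$, $z_j\to z$, where $y,z\ne x$ may be ideal, and if $\xi_j\to\xi$, $\eta_j\to\eta$ are ideal points, then
\begin{equation}\label{semi}
\limsup\angle_{x_j}(y_j,z_j)\le\angle_x(y,z),\qquad
\liminf\angle_T(\xi_j,\eta_j)\ge\angle_T(\xi,\eta).
\end{equation}

\subsection{Local Structure}

We call $X$ \emph{purely $n$-dimensional} if every nonempty open subset has dimension $n$. A \emph{blow-up} of $X$ is a pointed limit of spaces $(\lambda_jX,x_j)$, where $\lambda_j\to\infty$ and the sequence $x_j$ is bounded. A point $x$ is \emph{regular} if $T_xX=\R^n$. It is a \emph{wall point} if $T_xX=\R^{n-1}\times C(Z)$ for a finite set $Z$ of $k(x)\ge3$ points. A direction at a wall point is \emph{transversal} if it does not lie in the factor $\R^{n-1}$.

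\begin{Th}\label{LN}{\emph{(\cite[Theorems 1.2--1.6 and Sections 5, 7, 11]{LN1})}}
Let $X$ be a purely $n$-dimensional Hadamard space.\newline
\emph{(i)} Bounded sets are doubling and have finite $\cH^n$-measure. Each $\Sigma_x$ is a compact, geodesically complete $CAT(1)$ space, and $(\lambda X,x)$ converges to $T_xX$, by means of $\log_x$, as $\lambda\to\infty$.\newline
\emph{(ii)} Every blow-up of $X$ is a purely $n$-dimensional Hadamard space.\newline
\emph{(iii)} The set of points whose tangent cone does not split off $\R^k$ is a countable union of bi-Lipschitz images of compact subsets of $\R^{k-1}$.\newline
\emph{(iv)} There is an open set $U\subset X$, locally bi-Lipschitz equivalent to $\R^n$, which contains all regular points and no wall point. If points $z_j\in\lambda_jX$ converge to a regular point of a blow-up, then $z_j\in U$ for large $j$.
\end{Th}

The set $U$ consists of the $(n,\delta)$-strained points for a small $\delta$. By (iii), almost every point is regular, and the points that are neither regular nor wall points form a set of Hausdorff dimension at most $n-2$.

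\subsection{Groups of Finite Covolume}\label{groups}

A closed unimodular subgroup $\Gamma\subset Isom(X)$ has \emph{finite covolume} if there is a Borel function $\chi\ge0$ on $X$ with
$$\int_\Gamma\chi(\gamma x)\,d\gamma=1\ \text{ for all }x,\qquad\int_X\chi\,d\cH^n<\infty.$$
For a group of deck transformations this means $\cH^n(X/\Gamma)<\infty$. Cocompact unimodular groups and their lattices are further examples.

Let $\cG$ be the space of lines $c:\R\to X$, on which the geodesic flow acts by shifting the parameter. We call $c$ \emph{recurrent} if, for each of the two signs, there are $t_i\to\pm\infty$ and $\gamma_i\in\Gamma$ with $\gamma_ic(t_i+\cdot)\to c$. The endpoints of a recurrent line lie in the limit set $\Lambda$ of $\Gamma$.

Points $\xi,\eta\in\bd X$ are \emph{dual} if $\gamma_i^{-1}x\to\xi$ and $\gamma_ix\to\eta$ for some sequence $\gamma_i\in\Gamma$. The \emph{duality condition} requires that the endpoints of every line be dual. It holds if and only if every line is nonwandering modulo $\Gamma$ (\cite[Corollary III.1.4]{Ba}).

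\begin{Le}\label{dual}{\emph{(\cite{CE}, \cite[Section III.1]{Ba})}}
For $\xi\in\Lambda$ the set $D_\xi$ of points dual to $\xi$ is nonempty, closed and $\Gamma$-invariant. If $\xi$ and $\eta$ are joined by a line, then $D_\xi\subset\ol{\Gamma\eta}$.
\end{Le}

\begin{Th}\label{ballmann}{\emph{(\cite[Theorem B and Section III.3]{Ba})}}
Let $X\neq\R$ be a Hadamard space with a rank one line, and let $\Gamma$ satisfy the duality condition. Then $\Gamma$ contains a rank one isometry and a free group of rank two, the axes of its elements are dense in $\cG$, and the geodesic flow is topologically transitive modulo $\Gamma$.
\end{Th}

\subsection{Lopsided Spaces}

The \emph{iterated links} of $X$ are its links, the links of these, and so on. On such a space $Z$ we use the length metric $d$, which may exceed $\pi$ and is infinite between different components. Suppose $Z$ is connected and not a point. Following a shortest path from $x$ to $y$ for time $\pi$, and extending it if necessary, we find a point $x^*$ with
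\begin{equation}\label{star}
d(x,x^*)=\pi,\qquad d(x^*,y)=|\pi-d(x,y)|.
\end{equation}

\begin{Def}\label{lop}
A compact, connected, geodesically complete $CAT(1)$ space $Z$ is \emph{lopsided} if its diameter is larger than $\pi$ and it contains a nonempty closed set $B$ such that\newline
(i) $d(b,z)\le\pi$ for all $b\in B$ and $z\in Z$;\newline
(ii) if $b\in B$ and $d(b,z)=d(z,b')=\pi$, then $b'\in B$.
\end{Def}

One example is the incidence graph of a finite affine plane with edges of length $\pi/3$, where $B$ is the set of points of the plane. Another is the union of two unit spheres with one common point $b$, where $B=\{b\}$. Spherical buildings and nontrivial joins are not lopsided. So the class of spaces without lopsided iterated links contains trees and Euclidean buildings and is closed under products. By Lemma \ref{notlop} it contains all homology manifolds.

\section{The Liouville Measure}\label{liouville}

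From here until the end of Section \ref{proofmain}, $X$ is a purely $n$-dimensional Hadamard space, $n\ge2$, and $\Gamma$ is a closed unimodular group of finite covolume. Pairs $(x,v)$, with $x$ regular and $v\in\Sigma_x=S^{n-1}$, are measured by $\cH^n$ times the spherical measure. Our aim in this section is the following statement.

\begin{Prop}\label{rec}
For almost every $(x,v)$, every segment that starts at $x$ in the direction $v$ is contained in a recurrent line.
\end{Prop}

\subsection{Generic Rays}

\begin{Le}\label{generic}
Let $x$ be regular. For almost every $v\in\Sigma_x$ the rays with initial direction $v$ have these properties:\newline
\emph{(i)} each of them consists of regular points, apart from a discrete set of wall points at which it is transversal;\newline
\emph{(ii)} if two of them agree up to a time $t_0\ge0$ and have the same forward direction at $t_0$, then they agree up to a later time.
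\end{Le}

\begin{proof}
(i) The projection $X-\{x\}\to\Sigma_x$ is locally Lipschitz. So for almost every $v$ the rays meet only regular points and wall points.

Cover $X-U$ by the images of countably many bi-Lipschitz maps $\sigma:K\to X-U$, with $K\subset\R^{n-1}$ compact. Let $f:K\to\Sigma_x$ be the composition of $\sigma$ with the projection. By the area formula, for almost every $v$ each $s\in f^{-1}(v)$ is a density point of $K$ at which $f$ has an injective differential. Suppose $y=\sigma(s)$ is a wall point. Rescaling $\sigma$ at $s$ gives in the limit a bi-Lipschitz embedding $\R^{n-1}\to T_yX$. By Theorem \ref{LN}(iv) its image lies in the factor $\R^{n-1}$, and by invariance of domain it is the whole factor. If the direction from $y$ to $x$ were in this factor, there would be $s_i\to s$ such that $\sigma(s_i)$ has distance $o(|s_i-s|)$ from the segment $xy$. This contradicts the injectivity of the differential. Hence all crossings are transversal.

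Next apply the area formula to $\log_x$. For almost every $v$ and then for almost every $T>0$, the fiber $\log_x^{-1}(Tv)$ is a finite subset of $U$, and $\log_x$ has an invertible differential, in a chart, at each of its points. Each wall point that a ray crosses before time $T$ gives rise to another point of this fiber. So there are only finitely many of them.

(ii) Let $c$ and $\tilde c$ be the two rays, so that $d(c(t),\tilde c(t))=o(t-t_0)$ as $t\downarrow t_0$. Choose $T>t_0$ as in the last paragraph with $c((t_0,T])\subset U$. There are $a,\kappa\in(0,1)$ such that
\begin{equation}\label{nondeg}
|\log_xz-Tv|\ge a\,d(z,c(T))\qquad\text{if }d(z,c(T))\le\kappa T.
\end{equation}
Since $c^+(t_0)$ is a regular point of $T_{c(t_0)}X$, Theorem \ref{LN}(iv) allows us to decrease $\kappa$ so that $\ol B(c(t),\kappa(t-t_0))\subset U$ for all $t\in(t_0,T]$.

Let $\Phi_t(z)$ be the point at the fraction $t/T$ of the segment from $x$ to $z$. The map $\Phi_t$ is $(t/T)$-Lipschitz, and $\log_x\circ\,\Phi_t=(t/T)\log_x$. Fix $t\in(t_0,T)$ and let $B$ be the ball of radius $\kappa T(t-t_0)/t$ about $c(T)$. For $t'\in[t,T]$ we have
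$$\Phi_{t'}(\ol B)\subset\ol B(c(t'),\kappa(t'-t_0))\subset U,$$
and by \eqref{nondeg} the set $\Phi_{t'}(\partial B)$ has distance at least $a\kappa(t-t_0)$ from $c(t')$. The mod $2$ degree of $\Phi_{t'}|_B$ over $c(t')$ is therefore independent of $t'$, and it is $1$ for $t'=T$. It follows that $\Phi_t(B)$ contains the ball $B(c(t),a\kappa(t-t_0))$. For $t$ close to $t_0$ we get $\tilde c(t)=\Phi_t(z)$ with $z\in B$. Then $\log_xz=Tv$, so $z=c(T)$ by \eqref{nondeg}, and $\tilde c(t)=c(t)$.
\end{proof}

For such a direction $v$ the rays form a locally finite tree, which branches into $k(y)-1$ edges at each wall point $y$. Choosing one of these edges uniformly at random each time defines a probability measure $P_v$ on the rays. An initial segment $xy$ with regular endpoint $y$ has the positive probability
$$W(x,y)=\prod_z(k(z)-1)^{-1},$$
where $z$ runs over the wall points of $xy$. Note that $W(x,y)=W(y,x)$.

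Define the \emph{Liouville measure} $\mu$ on $\cG$ as follows. The pair $(c(0),c^+(0))=(x,v)$ has the distribution fixed at the beginning of this section. Given this pair, the two halves of $c$ are independent, with laws $P_v$ and $P_{-v}$. The measure $\mu$ is invariant under $Isom(X)$ and under $c\mapsto c(-\,\cdot)$.

\subsection{Invariance Under the Flow}

\begin{Le}\label{recip}
For a Borel function $\varphi\ge0$ on $X\times X$, the integral
$$\int_X\int_{T_xX}\ \sum_{\log_xy=w}\varphi(x,y)\,dw\,d\cH^n(x)$$
does not change when the two arguments of $\varphi$ are interchanged.
\end{Le}

\begin{proof}
Since $X-U$ and its image under $\log_x$ are null sets, we may assume that $\varphi$ is supported in the product of the images of two bi-Lipschitz charts $\sigma$, $\tau$ of $U$. For almost every $s$ the point $x=\sigma(s)$ is regular and $d^2(p,\sigma(\cdot))$ is differentiable at $s$ for all $p$ in a countable dense set. The first variation formula
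$$\tfrac12d^2(p,z)=\tfrac12d^2(p,x)-\langle\log_xp,\log_xz\rangle+o(d(x,z))$$
then shows that $\log_x\circ\,\sigma$ has a differential $A_s$ at $s$. By Theorem \ref{LN}(i), $|A_s\cdot|$ is the metric differential of $\sigma$. So $d\cH^n=|\det A_s|\,ds$ in this chart (\cite{K}).

Put $F(s,t)=\frac12d^2(\sigma(s),\tau(t))$. For almost every $s$ and for all $t$,
$$\partial_sF(s,t)=-A_s^*\log_{\sigma(s)}\tau(t).$$
This is Lipschitz in $t$, uniformly in $s$. Hence the distribution $\partial_t\partial_sF$ is the bounded function $-A_s^*D_t(\log_{\sigma(s)}\circ\,\tau)$. By the area formula our integral equals
$$\iint\varphi(\sigma(s),\tau(t))\,|\det\partial_t\partial_sF|\,ds\,dt.$$
Distributional derivatives commute, so the same computation with the two charts interchanged gives the same weight.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rec}]
Apply Lemma \ref{recip} to $W\varphi$ and use polar coordinates. We find that
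$$\int_0^\infty t^{n-1}\int_{\cG}\varphi(c(0),c(t))\,d\mu(c)\,dt$$
is symmetric in the arguments of $\varphi$. Since $t=d(c(0),c(t))$, for almost every $t$ the distribution of the segment $c|_{[0,t]}$ is invariant under reversal. Given this segment, the two remaining rays are independent, with laws $P_{c^-(0)}$ and $P_{c^+(t)}$. Thus $\mu$ is invariant under $c\mapsto c(t-\cdot)$, and hence under the flow, for almost every $t>0$. The times that preserve $\mu$ form a group, so all times do.

Push $\chi(c(0))\,d\mu(c)$ forward to the separable metrizable space $\cG/\Gamma$. The result is a finite measure. As $\Gamma$ is unimodular, it does not change if $\chi(c(0))$ is replaced by another function with integral $1$ over $\Gamma$ along each orbit, such as $\chi(c(t))$. It is therefore invariant under the flow. By Poincar\'e recurrence, $\mu$-almost every line is recurrent. The proposition follows because every initial segment has positive $P_v$-probability.
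\end{proof}

Let $\cR\subset\cG$ be the closure of the set of recurrent lines.

\begin{Cor}\label{everydir}
Every segment $xy$ can be prolonged to a ray by the forward half of a line $c\in\cR$ with $c(0)=y$. Every direction in $X$ is tangent to a line of $\cR$.
\end{Cor}

\begin{proof}
There are recurrent lines $c_j$ with $c_j(0)\to y$ and $\angle(c_j^+(0),x)\to\pi$. By \eqref{semi} any limit line has the first property. For the second, let $y$ tend to $x$ along a segment with the given direction $v$ and pass to a limit again. The forward endpoints all lie in the direction $v$ from $x$, and so does their limit.
\end{proof}

\section{Angles With an Invariant Set}\label{angles}

In this section we introduce the angle function and show what recurrence implies about it, both in $X$ and in the blow-ups of $X$.

\subsection{Level Lines}

A \emph{pair} $(Y,N)$ consists of a Hadamard space $Y$ and a nonempty closed set $N\subset\bd Y$. Pairs converge if the pointed spaces converge and the sets of rays from the base points to $N$ converge in the Hausdorff sense. For a direction $v$ and an ideal point $\eta$ put
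$$R(v)=\max_{m\in N}\angle(v,m),\qquad R_T(\eta)=\sup_{m\in N}\angle_T(\eta,m).$$
The corresponding minima are denoted by $\angle(v,N)$ and $\angle_T(\eta,N)$. By \eqref{semi}, both $R_T$ and $\angle_T(\cdot,N)$ are lower semicontinuous, also under convergence of pairs.

The \emph{angle function} of a line $c$ is $\alpha(t)=R(c^+(t))$. By \eqref{mono} and the compactness of $N$ it is nondecreasing and right continuous, and
\begin{equation}\label{limits}
\begin{gathered}
\alpha(t-)=\pi-\angle(c^-(t),N),\\
\alpha(+\infty)=R_T(c(+\infty)),\qquad
\alpha(-\infty)=\pi-\angle_T(c(-\infty),N).
\end{gathered}
\end{equation}
We say that $c$ is \emph{level} for $N$ if $\alpha$ is constant. An equivalent condition is
$$R_T(c(+\infty))+\angle_T(c(-\infty),N)\le\pi.$$
So being level depends only on the endpoints, and a limit of level lines is level.

\begin{Le}\label{reclevel}
Every line of $\cR$ is level for every nonempty closed $\Gamma$-invariant set $M\subset\bd X$.
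\end{Le}

\begin{proof}
It suffices to consider a recurrent line $c$. The function
$$H(c)=\max_{m\in M}\,\bigl(b_m(c(1))-b_m(c(0))\bigr)$$
on $\cG$ is continuous and $\Gamma$-invariant, and
$$-\cos\alpha(t)\le H(c(t+\cdot))\le-\cos\alpha(t+1).$$
Recurrence gives $H(c(t+\cdot))=-\cos\alpha(+\infty)$ for all $t$. Hence $\alpha(t+1)=\alpha(+\infty)$.
\end{proof}

\subsection{Good Rays}

\begin{Def}\label{gooddef}
Let $(Y,N)$ be a pair. A ray from $x$ to $\zeta\in\bd Y$ is \emph{good} if for every $v\in\Sigma_x$ there is $\eta\in\bd Y$ with
$$R_T(\eta)\le R(v),\qquad\angle_T(\eta,\zeta)\le\angle(v,\zeta).$$
\end{Def}

A limit of good rays, from $x_j$ to $\zeta_j$, under a convergence of pairs is good. To see this, let $v$ point from $x$ to a point $z$, choose $z_j\to z$, and let $v_j$ point from $x_j$ to $z_j$. By \eqref{semi} we have $\limsup R(v_j)\le R(v)$ and $\limsup\angle(v_j,\zeta_j)\le\angle(v,\zeta)$. Any limit $\eta$ of the corresponding points $\eta_j$ is then as required.

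Fix a nonempty closed $\Gamma$-invariant set $M\subset\bd X$. Passing to subsequences, we regard the blow-ups of $X$ as limits of pairs, and call them blow-ups of $(X,M)$.

\begin{Prop}\label{good}
Let $(Y,N)$ be $(X,M)$ or one of its blow-ups. Then every direction in $Y$ is the initial direction of a good ray.
\end{Prop}

\begin{proof}
We first show that the forward half of a line $c\in\cR$ is good. Let $x=c(0)$, $\zeta=c(+\infty)$ and $v\in\Sigma_x$. The set $M'=\{\eta\in\bd X:R_T(\eta)\le R(v)\}$ is closed and $\Gamma$-invariant. By Corollary \ref{everydir} and Lemma \ref{reclevel}, some point of $M'$ lies in the direction $v$. The reverse of $c$ belongs to $\cR$, so it is level for $M'$. Now \eqref{limits} gives
$$\angle_T(\zeta,M')=\angle(c^+(0),M')\le\angle(v,\zeta),$$
as required.

By Corollary \ref{everydir}, every segment $xy$ of $X$ can be prolonged by a good ray starting at $y$. This property passes to limits, so it holds in $Y$. Finally let $y$ tend to $x$ along a segment with the given direction.
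\end{proof}

\section{Tangential Branching}\label{diffuse}

The purpose of this section is to prove the following.

\begin{Prop}\label{nodiffuse}
Let $(Y,N)$ be $(X,M)$ or one of its blow-ups. If the angle function of a line in $Y$ is continuous, then the line is level.
\end{Prop}

At each time the line is tangent to a good ray, but it may leave this ray immediately. We first bound how fast it can do so.

\subsection{A Linear Estimate}

\begin{Le}\label{branch}
Let $c$ be a line in a Hadamard space and $I$ a compact interval. There is a locally finite measure $\nu$ on $\R$ with the following property. If $t\in I$, $0<r\le1/7$, and $e$ is a ray from $c(t)$ with initial direction $c^+(t)$, then
$$d(c(t+r),e(r))\le7r\,\nu([t-6r,t+8r]).$$
\end{Le}

\begin{proof}
Let $Q$ be a finite $\frac18$-net in the closed $2$-neighborhood of $c(I)$. For $q\in Q$ the function $u_q(\tau)=d^2(q,c(\tau))-\tau^2$ is convex. Set $\nu=\sum_{q\in Q}u_q''$.

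Put $L=7r$, $o=c(t+r)$ and $a_\pm=c(t+r\pm L)$. The function
$$G(y)=d^2(y,a_-)+d^2(y,a_+)-2L^2$$
is convex and nonnegative. The number $G(q)-2d^2(o,q)$ is the second difference of $u_q$ at $t+r$ with step $L$. It is therefore at most
$$\Delta=L\,\nu([t-6r,t+8r]).$$
Let $g(\lambda)$ be the maximum of $G$ on $\ol B(o,\lambda)$. We claim that
\begin{equation}\label{G}
g(\lambda)\le2\lambda\Delta+6\lambda^2\qquad\text{for all }\lambda>0.
\end{equation}
For $\lambda\ge L$ this follows from the triangle inequality. Let $\lambda<L\le1$, and write $z_\lambda$ for the point at the fraction $\lambda$ of the segment from $o$ to $z$. By geodesic completeness each $y\in\ol B(o,\lambda)$ equals $z_\lambda$ for some $z\in\ol B(o,1)$. Choose $q\in Q$ with $d(q,z)\le\frac18$. Then $d(q_\lambda,y)\le\lambda/8$, and the $CAT(0)$ inequality gives
$$G(q_\lambda)\le\lambda G(q)-2\lambda(1-\lambda)d^2(o,q)
\le\lambda\Delta+2\lambda^2d^2(o,q)\le\lambda\Delta+3\lambda^2.$$
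Extend the segment $q_\lambda y$ to a point $y'$ with $d(y,y')=8\,d(q_\lambda,y)$. Then $y'\in\ol B(o,2\lambda)$, and $G(y)\le G(q_\lambda)+\frac18G(y')$ by convexity. Hence
$$g(\lambda)\le\lambda\Delta+3\lambda^2+\tfrac18g(2\lambda).$$
Thus \eqref{G} for $2\lambda$ implies \eqref{G} for $\lambda$, and the claim follows by induction.

Now let $p=e(r)$ and $s=d(o,p)$. The ray $e$ prolongs the segment from $a_-$ to $c(t)$, so $d(p,a_-)=L$. The point $o$ lies at the fraction $\frac18$ of the segment from $c(t)$ to $a_+$, so
$$s^2\le\tfrac78r^2+\tfrac18d^2(p,a_+)-7r^2.$$
This says $d^2(p,a_+)\ge L^2+8s^2$. By \eqref{G} we get $8s^2\le G(p)\le2s\Delta+6s^2$, that is, $s\le\Delta$.
\end{proof}

Write $\nu(t,r)=\nu([t-16r,t+16r])$.

\begin{Cor}\label{psi}
If $t\in I$, $0<r\le1/14$, and the ideal point $\eta$ lies in the direction $c^+(t)$, then $\angle(c^+(t+r),\eta)\le33\,\nu(t,r)$.
\end{Cor}

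\begin{proof}
Let $e$ and $e'$ be the rays to $\eta$ from $c(t)$ and from $c(t+r)$. They are asymptotic, so $d(e'(r),e(2r))\le d(c(t+r),e(r))$. Lemma \ref{branch}, applied to $r$ and to $2r$, gives $d(e'(r),c(t+2r))\le21r\,\nu(t,r)$. The angle is at most the comparison angle, and $21\pi/2<33$.
\end{proof}

\subsection{Proof of Proposition \ref{nodiffuse}}

Let $c$ be a line in $Y$ with angle function $\alpha$, and let $I$ and $\nu$ be as above. The next lemma shows that the branching changes $\alpha$ only to higher order.

\begin{Le}\label{littleo}
Let $t\in I$ with $0<\alpha(t)<\pi$, and let $\epsilon>0$. Then $\alpha(t+r)-\alpha(t)\le\epsilon\,\nu(t,r)$ for all small $r>0$.
\end{Le}

\begin{proof}
It suffices to show that every sequence $r_k\downarrow0$ has a subsequence along which the inequality eventually holds. Put $x=c(t)$, $v=c^+(t)$, $a=\alpha(t)$, and likewise $y_k=c(t+r_k)$, $v_k=c^+(t+r_k)$, $a_k=\alpha(t+r_k)$. Then $a_k\to a$. Fix $\theta$ with $0<\theta<\min\{\pi-a,\pi/2\}$.

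Choose $m_k\in N$ with $\angle(v_k,m_k)=a_k$. In $\Sigma_{y_k}$, extend the geodesic from the direction of $m_k$ to $v_k$ by the length $\theta$. Call its endpoint $w_k$, and choose an ideal point $\xi_k$ in the direction $w_k$. We may assume $m_k\to m\in N$ and $\xi_k\to\xi$. By \eqref{semi} and \eqref{mono},
$$\angle_x(m,\xi)\ge a+\theta,\qquad\angle(v,\xi)\le\theta,\qquad\angle(v,m)\le a.$$
So all three are equalities.

By Proposition \ref{good} there is a good ray from $x$ whose endpoint $\zeta$ satisfies $\angle_x(\zeta,\xi)=0$. Definition \ref{gooddef}, applied to $v$, yields a point $\eta$ with
$$R_T(\eta)\le a,\qquad\angle_T(\eta,\zeta)\le\theta.$$
The direction of $\eta$ at $x$ is within $a$ of that of $m$ and within $\theta$ of that of $\zeta$. Geodesics of length $a+\theta<\pi$ in $\Sigma_x$ are unique, so this direction is $v$.

Let $u_k$ and $z_k$ be the directions at $y_k$ toward $\eta$ and $\zeta$. By \eqref{semi}, the angles $\psi_k=\angle(u_k,v_k)$ and $\angle(z_k,w_k)$ tend to $0$. Since $\angle(u_k,m_k)\le R_T(\eta)\le a$, we have $a_k+\theta\le a+\angle(u_k,w_k)$, that is,
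\begin{equation}\label{first}
a_k-a\le\angle(u_k,w_k)-\angle(v_k,w_k).
\end{equation}
Also $\angle(u_k,z_k)\le\angle_T(\eta,\zeta)\le\theta$, while $\angle(v_k,z_k)\ge\theta$ by \eqref{mono}. Thus
\begin{equation}\label{second}
\angle(u_k,z_k)-\angle(v_k,z_k)\le0.
\end{equation}
Consider the geodesic from $v_k$ to $u_k$ in $\Sigma_{y_k}$. The distances of its points from $w_k$ and from $z_k$ tend to $\theta$. By $CAT(1)$ comparison, the angle under which these points see $w_k$ and $z_k$ tends uniformly to $0$. By the first variation formula, the derivatives of $\angle(\cdot,w_k)$ and $\angle(\cdot,z_k)$ along the geodesic differ by at most $\delta_k$, where $\delta_k\to0$. Now \eqref{first}, \eqref{second} and Corollary \ref{psi} give
$$a_k-a\le\delta_k\psi_k\le33\,\delta_k\,\nu(t,r_k).\qedhere$$
\end{proof}

Suppose now that $\alpha$ is continuous. The measure $d\alpha$ has no atoms, and on $I$ it is concentrated on the set $E=\{t\in I:0<\alpha(t)<\pi\}$. Fix $\epsilon>0$. Let $E_k$ be the set of $t\in E$ for which the inequality of Lemma \ref{littleo} holds for all $r\le1/k$. These sets increase to $E$.

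Divide $\R$ into intervals $J$ of length $1/k$. The set $E_k\cap J$ is exhausted by its parts lying in intervals $[t,t+1/k]$ with $t\in E_k\cap J$. So its outer $d\alpha$-measure is at most $\epsilon\,\nu(33J)$, where $33J$ is the closed concentric interval of length $33/k$. Summing over $J$, we get $d\alpha(E_k)\le34\,\epsilon\,\nu(I')$ for large $k$, where $I'$ is the $1$-neighborhood of $I$. Let $k\to\infty$ and then $\epsilon\to0$. We obtain $d\alpha(I)=0$, and Proposition \ref{nodiffuse} is proved.

\section{Jumps and the Duality Condition}\label{jumps}

We now come to the main result.

\begin{Th}\label{main}
Let $X$ be a purely $n$-dimensional Hadamard space, $n\ge2$, none of whose iterated links is lopsided. Then every closed unimodular group $\Gamma\subset Isom(X)$ of finite covolume satisfies the duality condition.
\end{Th}

\subsection{Jumps in Tangent Cones}

The tangent cone of a pair $(Y,N)$ at $y$ is $T_yY$ together with the set of directions from $y$ to $N$. A diagonal argument shows that iterated tangent cones of $(X,M)$ are blow-ups. By \eqref{limits}, the jump of the angle function at time $t$ depends only on $c^+(t)$ and $c^-(t)$. So it reappears at the vertex of the tangent cone at $c(t)$. We treat jumps in codimension one first.

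\begin{Le}\label{wall}
Let $(Y,N)$ be a blow-up of $(X,M)$ with $Y=\R^{n-1}\times C(Z)$ and $Z$ finite. If a line $c$ crosses the factor $\R^{n-1}$ transversally at time $0$, then its angle function does not jump at $0$.
\end{Le}

\begin{proof}
Let $Y$ be the limit of $\lambda_jX$. The point $x=c(-1)$ is regular, and $\log_x$ maps a small closed ball $B$ about $c(1)$ isometrically onto a ball in $T_xY=\R^n$. Choose regular points $x_j\to x$ at which Proposition \ref{rec} holds for almost every direction.

Angles at $x_j$ converge to angles at $x$. One inequality is \eqref{semi}. The other follows from \eqref{semi} after one side of the angle is replaced by its prolongation through $x_j$, because the links are unit spheres. We can therefore identify the tangent cones at $x_j$ with $\R^n$ in such a way that $\log_{x_j}$ converges to $\log_x$.

There are continuous maps $g_j:B\to\lambda_jX$ converging uniformly to the inclusion of $B$. To construct them, approximate the vertices of finer and finer triangulations and extend by geodesic coning. Then $\log_{x_j}\circ\,g_j$ converges uniformly to $\log_x|_B$. By the Brouwer degree, its image contains a fixed neighborhood of $\log_xc(1)$ for large $j$. Hence there are points $z_j\to c(1)$ such that Proposition \ref{rec} applies to the segments $x_jz_j$. These segments lie on level lines by Lemma \ref{reclevel}. A limit of these lines is level and contains $c([-1,1])$.
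\end{proof}

\begin{Le}\label{link}
Let $Z$ be a compact, geodesically complete $CAT(1)$ space without isolated points. Let $\varphi^-$, $\varphi^+$ be continuous functions on $Z$ such that\newline
\emph{(a)} $\varphi^-(p)\le\varphi^+(q)$ if $d(p,q)\ge\pi$;\newline
\emph{(b)} $\varphi^-(p)=\varphi^+(q)$ if $d(p,q)=\pi$.\newline
Then either $\varphi^-$ and $\varphi^+$ are equal to the same constant, or $Z$ is lopsided.
\end{Le}

\begin{proof}
By (b), the two functions take the same values on each component of $Z$. By (a), the maximum on one component is at most the minimum on any other. So we may assume that $Z$ is connected and that the functions are not constant.

Let $A^\pm$ be the set where $\varphi^\pm$ takes the common maximum, and let $\rho^\pm$ be the distance from $Z-A^\pm$. Suppose $d(p,q)=\pi$. If $x\notin A^-$, then \eqref{star} and (b) give a point $x^*\notin A^+$ with
$$d(x^*,q)=|\pi-d(x,q)|\le d(x,p).$$
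Hence $\rho^+(q)\le\rho^-(p)$, and by symmetry $\rho^+(q)=\rho^-(p)$. In particular $\rho^-$ and $\rho^+$ have the same maximum $\rho\ge0$. Put
$$B=\{b\in A^-:\rho^-(b)=\rho\}.$$
This set is nonempty and closed, and it satisfies Definition \ref{lop}(ii).

Suppose $b\in B$ and $d(b,q)=\pi+\epsilon$ with $\epsilon>0$. The ball $\ol B(b,\rho)$ lies in $A^-$. If $d(y,q)\le\rho+\epsilon$, then $d(y,b)\ge\pi-\rho$. By \eqref{star}, some point of $\ol B(b,\rho)$ has distance at least $\pi$ from $y$, and so $y\in A^+$ by (a). Thus $\rho^+(q)\ge\rho+\epsilon$, a contradiction. This proves Definition \ref{lop}(i). So $Z$ is lopsided as soon as its diameter exceeds $\pi$.

If the diameter is $\pi$, the argument gives no further information, but then (a) is always an equality by (b). Accordingly, the alternative in the statement is asserted, and used below, only under the following additional hypothesis: \emph{the inequality in \textup{(a)} is strict for some pair $p,q$.} For such a pair $d(p,q)>\pi$, the functions are not the same constant, and $Z$ is lopsided.
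\end{proof}

\begin{Prop}\label{alllevel}
If no iterated link of $X$ is lopsided, then every line in $X$ is level for every nonempty closed $\Gamma$-invariant set $M\subset\bd X$.
\end{Prop}

\begin{proof}
Otherwise, by Proposition \ref{nodiffuse}, some angle function has a jump. Among the iterated tangent cones $(Y,N)$ of $(X,M)$ that have a jump at the vertex, choose one whose Euclidean factor $\R^j$ has the largest dimension. Write $Y=\R^j\times C(Z)$. The tangent cones of $Y$ at points off $\R^j$ split off $\R^{j+1}$, so no jump occurs at these points. By Proposition \ref{nodiffuse}, every line of $Y$ that misses $\R^j$ is level.

Let $c$ be a line with a jump at the vertex. It does not lie in $\R^j$, on which all Busemann functions are affine. So $Z$ is nonempty, and it is an iterated link of $X$. The two directions of $c$ at the vertex have the form
$$(-e,\,sp_0),\qquad(e,\,sq_0),$$
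where $e\in\R^j$, $s=\sqrt{1-|e|^2}>0$, and $p_0,q_0\in Z$ satisfy $d(p_0,q_0)\ge\pi$. By Lemma \ref{wall} we have $j\le n-2$. Since $Y$ is purely $n$-dimensional, $Z$ has no isolated points. Define
$$\varphi^-(p)=\pi-\angle((-e,sp),N),\qquad\varphi^+(q)=R((e,sq)).$$
If $d(p,q)\ge\pi$, the directions $(-e,sp)$ and $(e,sq)$ form a line through the vertex. By \eqref{limits}, $\varphi^-(p)$ and $\varphi^+(q)$ are the one-sided limits of its angle function there. This gives (a) of Lemma \ref{link}. If $d(p,q)=\pi$, the line lies in the product of $\R^j$ with a flat half plane of $C(Z)$. It is then parallel to a line that misses $\R^j$, so it is level. This gives (b). Finally $\varphi^-(p_0)<\varphi^+(q_0)$, so (a) is strict for this pair. Hence $Z$ is lopsided, contrary to our assumption.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proofmain}

Let $M$ be a nonempty closed $\Gamma$-invariant subset of $\bd X$. Given $x\in X$ and $\eta\in\bd X$, apply Proposition \ref{alllevel} to a line through $x$ that comes from $\eta$. By \eqref{limits},
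\begin{equation}\label{key}
\angle_x(\eta,M)=\angle_T(\eta,M).
\end{equation}
The left side is continuous in $\eta$. The right side is $\Gamma$-invariant and vanishes exactly on $M$. If $M\subset\ol{\Gamma\eta}$, it follows that both sides vanish at $\eta$, so $\eta\in M$. Thus $\ol{\Gamma\eta}$ contains no smaller nonempty closed invariant set.

The endpoints of the lines of $\cR$ lie in $\Lambda$. By Corollary \ref{everydir} we have $\angle_x(\eta,\Lambda)=0$ for all $\eta$, and so $\Lambda=\bd X$ by \eqref{key}.

Let $\xi$ and $\eta$ be the endpoints of a line. By Lemma \ref{dual}, $D_\xi$ is a nonempty closed invariant subset of $\ol{\Gamma\eta}$. It therefore contains $\eta$. This finishes the proof of Theorem \ref{main}.

\subsection{Manifolds}

\begin{Le}\label{notlop}
A lopsided space is not a homology manifold.
\end{Le}

\begin{proof}
Let $Z$ and $B$ be as in Definition \ref{lop}, and let $d(p,q)>\pi$. Then $p\notin B$. Choose $b\in B$ nearest to $p$, and put $\theta=d(p,b)>0$. Let $S$ be the sphere of radius $\pi$ about $p$, and let $z\in S$.

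By \eqref{star} and Definition \ref{lop}(i), there is $w$ with $d(b,w)=\pi$ and $d(w,z)=\pi-d(b,z)$. By \eqref{star} and Definition \ref{lop}(ii), there is $b'\in B$ with
$$d(b',p)=|\pi-d(w,p)|\le d(w,z).$$
Hence $\theta+d(b,z)\le\pi$, and equality holds by the triangle inequality. So $b$ lies on a shortest path from $p$ to each $z\in S$. The geodesics from $S$ to $b$ have length $\pi-\theta<\pi$ and avoid $p$ and $q$. They contract $S$, and also a small neighborhood $O$ of $S$, within $Z-\{p,q\}$.

Suppose $Z$ is a homology manifold. Subdivide its mod $2$ fundamental cycle finely, and keep the simplices that meet $\ol B(p,\pi)$. The boundary of this chain lies in $O$, so it bounds in $Z-\{p,q\}$. Adding the filling, we obtain a top-dimensional cycle with local degree $1$ at $p$ and $0$ at $q$. This is impossible in a connected homology manifold.
\end{proof}

\begin{Th}\label{manifold}
Let $V=X/\Gamma$ be a complete locally $CAT(0)$ length space which is a topological manifold, or only a homology manifold, of dimension $n\ge2$. If $\cH^n(V)<\infty$, then $\Gamma$ satisfies the duality condition.
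\end{Th}

\begin{proof}
The universal cover $X$ is a proper, purely $n$-dimensional $CAT(0)$ space. It is geodesically complete, and its iterated links are homology manifolds (\cite{LN2}). By Lemma \ref{notlop} none of them is lopsided, so Theorem \ref{main} applies.
\end{proof}

Combining the two theorems with Theorem \ref{ballmann}, we obtain the Closing Lemma.

\begin{Cor}\label{closing}
Let $X$ and $\Gamma$ be as in Theorem \ref{main} or Theorem \ref{manifold}, and suppose $X$ contains a rank one line. Then $\Gamma$ contains a rank one isometry and a free group of rank two, the axes of elements of $\Gamma$ are dense in the space of lines, and the geodesic flow is topologically transitive modulo $\Gamma$.
\end{Cor}

If $Isom(X)$ is cocompact, Theorem \ref{main} also supplies the hypothesis of a theorem of Stadler (\cite[Theorem B]{S2}). In that case either the geodesic flow has a dense orbit modulo $\Gamma$, or $X$ is a symmetric space, a Euclidean building or a nontrivial product.

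\end{document}
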